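# Anderson localization at all energies on the continuum strip

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the continuum Anderson model on the strip ℝ×(0,1) has pure point spectrum with exponentially decaying eigenfunctions at all energies. The single-site potential has a fixed sign, the background is periodic, and the distribution is any bounded nondegenerate one, Bernoulli included. Exponential dynamical localization holds away from a discrete set of energies. For distributions with an absolutely continuous component, we also prove pure point spectrum at all energies in straight waveguides of any dimension, and outside the unperturbed spectrum for nonstationary random tubes in ℝ^d.

## 1. Introduction

### Two open problems

Boutet de Monvel, Stollmann and Stolz [BSS] proved that a random potential concentrated near a one-dimensional set creates no absolutely continuous spectrum outside the unperturbed spectrum. They left two problems open.

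1. Is the continuum Anderson model on a strip localized at *all* energies?
2. Is the spectrum created by a random tube pure point?

The first problem was posed again by Boumaza and Stolz [BS] and in the survey [B2]. The obstacle is that the Cauchy problem is ill posed and there are infinitely many transverse modes, so there are no transfer matrices.

To my knowledge, the best previous results are the following.

- Localization at all energies is known on the line (Damanik, Sims and Stolz [DSS]), and hence for separable strips. It is also known on discrete strips (Klein, Lacroix and Speis [KLS]; Macera and Sodin [MS]). Boumaza [B1] treats certain continuum models with finitely many channels.
- For nonseparable continuum waveguides and surface potentials, localization is known near the bottom of the spectrum [KS, KW, ACNT].
- Jakšić and Molchanov [JM] proved pure point surface spectrum outside [−4,4] for the discrete half-plane.

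The preprint [O] announces pure point spectrum on ℤ² for the uniform distribution. That statement concerns neither continuum operators nor singular distributions, and it is not used here.

### Results

All potentials are real and all Laplacians have Dirichlet boundary conditions.

On the strip ℝ×(0,1), let $V_0$ be bounded and 1-periodic in $x$. Let $\mu$ be a probability measure whose support $\mathcal A\subset L^\infty$ is norm compact and consists of functions vanishing outside a fixed bounded set. For $\omega\in\mathcal A^{\mathbb Z}$, with law $\mathbb P=\mu^{\mathbb Z}$, put
$$H_\omega=-\Delta+V_\omega,\qquad V_\omega(x,y)=V_0(x,y)+\sum_{n}\omega_n(x-n,y).$$
We assume:

**(A)** There are $a,b\in\mathcal A$ with $a\le b$ and $a\ne b$.

This covers $V_0+\sum q_nf(x-n,y)$ for every bounded, compactly supported $f\ge0$ with $f\neq0$, and all bounded nonconstant i.i.d. $q_n$. Let $\chi_n$ be the indicator of $\{n\le x<n+1\}$.

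**Theorem 1 (strip).** *Assume (A).*

*(i) Almost surely $H_\omega$ has pure point spectrum, and $\|\chi_n\psi\|$ decays exponentially in $|n|$ for every eigenfunction $\psi$.*

*(ii) There is a deterministic, locally finite set $\mathcal E\subset\mathbb R$ such that for every compact $I\subset\mathbb R\setminus\mathcal E$ there are $C,c>0$ with*
$$\mathbb E\sup_{|g|\le 1_I}\|\chi_m\,g(H_\omega)\,\chi_n\|\le Ce^{-c|m-n|}.$$

The supremum is over Borel functions, so it includes $g(E)=e^{-itE}1_I(E)$. Exceptional energies can occur already on the line [DSS, DLS].

Next let $X\subset\mathbb R^d$ be open and connected, and let $H_0=-\Delta+V_0$ on $X$ with $V_0$ bounded. Let $\Sigma\subset\mathbb R^d$ be quasi-one-dimensional, as in [BSS]:
$$\sup_r\#\{i\in\Sigma:r\le|i|<r+1\}<\infty .$$
Let the functions $f_i$ be uniformly bounded and supported in balls $B_i=B(i,r_0)$. Call $k\in\Sigma$ *definite* if $f_k$ has a fixed sign and is a.e. nonzero on some ball in $X$.

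Say that $\psi$ *decays almost exponentially* if $\|1_{|x|>R}\psi\|=O(\exp(-R^{1-\alpha}))$ for every $\alpha\in(0,1)$.

**Theorem 2 (tubes).** *Let $H=H_0+\sum_i q_if_i$. Suppose the $q_i$ are independent and uniformly bounded, and $\inf_i\mathbb P(|q_i|\le\varepsilon)>0$ for every $\varepsilon>0$. Let $m_k$ be the mass of the absolutely continuous part of the law of $q_k$. With probability at least*
$$1-\prod_{k\ \mathrm{definite}}(1-m_k),$$
*the spectrum of $H$ outside $\sigma(H_0)$ is pure point and the corresponding eigenfunctions decay almost exponentially.*

For bounded potentials, this proves the statement left open in [BSS, §4].

**Theorem 3 (waveguides).** *Let $D\subset\mathbb R^{d-1}$ be bounded, open and connected, and let $H=-\Delta+\sum_n q_nf(x-n,y)$ on $\mathbb R\times D$. Suppose $f\ge0$ is bounded, has bounded support, and is positive on a ball. Suppose the $q_n$ are bounded, nonconstant and i.i.d., with $0$ in the support of their law.*

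*Then almost surely $H$ has no absolutely continuous spectrum. If the law has a nonzero absolutely continuous part, then almost surely the whole spectrum is pure point and all eigenfunctions decay almost exponentially.*

For purely singular laws in Theorems 2 and 3, I do not exclude singular continuous spectrum.

### Method

Sections 2–6 prove Theorem 1. The global solutions of moderate growth form a finite-dimensional symplectic space, constructed by the Lyapunov–Perron method as in spatial dynamics [Mi]. The resulting cocycle depends on the whole configuration, but it has holonomies.

At very negative energy we verify a form of the pinching and twisting conditions of Bonatti, Avila and Viana (see [AV]). Analyticity carries an algebraic consequence of these conditions to all energies outside a discrete set. Ledrappier's invariance principle then excludes zero Lyapunov exponents.

Sections 7 and 8 prove Theorems 2 and 3. They are independent of Sections 2–6.

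A *solution* is always locally in the operator domain, up to the boundary. We use two standard facts for $H=-\Delta+V$ with $V$ bounded [S, PSW].

**(F1)** For bounded $I$, $\operatorname{tr}(1_\Lambda1_I(H)1_\Lambda)\le C|\Lambda|$, with $C$ depending only on $I$, $d$ and $\|V\|_\infty$.

**(F2)** There are a spectral measure $\rho$ and polynomially bounded solutions $\psi_{E,i}$ of $H\psi=E\psi$ such that
$$\langle\phi,g(H)\phi'\rangle=\int g(E)\sum_i\langle\phi,\psi_{E,i}\rangle\langle\psi_{E,i},\phi'\rangle\,d\rho(E).$$
Here $\phi,\phi'\in L^2$ and the bounded Borel function $g$ all have bounded support.

## 2. A finite-dimensional cocycle

View functions on the strip as maps from ℝ to $L^2(0,1)$, and write $(u,v)=\int_0^1uv\,dy$. The operator $A=-\partial_y^2$ has eigenvalues $\lambda_j=\pi^2j^2$. Let $u_j$ be the $j$-th mode of $u$. The Wronskian
$$W(u,v)=(u,v')-(u',v)$$
of two solutions is constant. More generally,
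$$(H-E)u=0,\quad (H-E)w=g\quad\Longrightarrow\quad W(u,w)'=-(u,g).\tag{1}$$

Fix $E_*\in\mathbb R$ and consider energies $E<E_*$. Let $B=\sup_\omega\|V_\omega\|_\infty$. Fix $M$ with
$$\lambda_M>E_*,\qquad d_M:=\lambda_{M+1}-\lambda_M>36B.$$
**The same $M$ serves for all $E<E_*$.** Put $\kappa_j=\sqrt{\lambda_j-E}$ and
$$\tau_1=(\kappa_M^2+d_M/3)^{1/2},\qquad \tau_2=(\kappa_M^2+2d_M/3)^{1/2}.$$

Let $F(\omega)=F(\omega,E)$ be the space of real solutions of $H_\omega u=Eu$ with $\|u(x)\|=O(e^{\tau_2|x|})$. Define
$$\operatorname{ev}_xu=(u_j(x),u_j'(x))_{j\le M}.$$
With $(\sigma\omega)_n=\omega_{n+1}$, the translation $u\mapsto u(\cdot+1)$ is a map $T(\omega):F(\omega)\to F(\sigma\omega)$. We write $T^n(\omega)$ for translation by $n$.

**Lemma 4.**

*(a) Each $\operatorname{ev}_s:F(\omega)\to\mathbb R^{2M}$ is an isomorphism. Uniformly in $\omega$ and locally uniformly in $E$,*
$$\|u(x)\|+\|u'(x)\|\le Ce^{\tau_1|x-s|}|\operatorname{ev}_su|.$$

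*(b) $W$ is nondegenerate on $F(\omega)$.*

*(c) Suppose $\omega$ and $\tilde\omega$ agree on a right half-line. For $u\in F(\omega)$ there is a unique $h^+u\in F(\tilde\omega)$ with $h^+u-u=O(e^{-\tau_2x})$ as $x\to+\infty$. The same bound holds for the derivative. The maps $h^+$ are symplectic, are compatible with composition, and commute with translation. There are analogous maps $h^-$ for left half-lines.*

*(d) In the coordinates $\operatorname{ev}_0$, the matrices of $W$, $T^{\pm1}$ and $h^\pm$ are jointly continuous in $E$ and the configurations, the half-line of agreement being fixed. They extend holomorphically to a complex disc about each $E_0<E_*$, with bounds uniform in the configurations.*

*Proof.* For $\tau\in[\tau_1,\tau_2]$, let $Y^0_\tau,Y^+_\tau,Y^-_\tau$ be the weighted sup-norm spaces of functions bounded on ℝ by multiples of $e^{\tau|x|},e^{-\tau x},e^{\tau x}$ respectively. Taking respectively $x_0=0,+\infty,-\infty$, define right inverses $K^0,K^+,K^-$ of $-\Delta-E$ by
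$$(Kg)_j(x)=\begin{cases}-\displaystyle\int_{x_0}^x\frac{\sinh\kappa_j(x-s)}{\kappa_j}\,g_j(s)\,ds,&j\le M,\\[2mm] \displaystyle\int_{\mathbb R}\frac{e^{-\kappa_j|x-s|}}{2\kappa_j}\,g_j(s)\,ds,&j>M.\end{cases}$$
The low-mode kernels are dominated by the one with $j=M$, and the high-mode kernels by the one with $j=M+1$. Hence, on the corresponding space,
$$\|K\|\le\frac1{\tau^2-\kappa_M^2}+\frac2{\kappa_{M+1}^2-\tau^2}\le\frac9{d_M},\qquad\|KV_\omega\|\le\frac14 .$$
The map $g\mapsto(Kg)'$ is bounded as well.

A function $u\in Y^0_\tau$ is a solution exactly when $u+K^0V_\omega u$ is a free solution in $Y^0_\tau$. Such free solutions contain only modes $j\le M$, and $\operatorname{ev}_0K^0=0$. Applying this with $\tau_1$ and with $\tau_2$, and translating, proves (a).

There are no nonzero free solutions in $Y_\tau^\pm$. Therefore
$$R^\pm_\omega g=(1+K^\pm V_\omega)^{-1}K^\pm g$$
is the unique solution of $(H_\omega-E)w=g$ in $Y^\pm_{\tau_2}$.

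For bounded, compactly supported real $g$, the function $v=R^+_\omega g-R^-_\omega g$ lies in $F(\omega)$. By (1) and $\tau_1<\tau_2$, we have $W(u,v)=\int(u,g)\,dx$ for all $u\in F(\omega)$. This proves (b).

In (c), the function $g=(V_{\tilde\omega}-V_\omega)u$ belongs to $Y^+_{\tau_2}$. Set $h^+u=u-R^+_{\tilde\omega}g$. Uniqueness holds because $F(\tilde\omega)\cap Y^+_{\tau_2}=0$, and it implies both compatibilities. Evaluating Wronskians as $x\to+\infty$ shows that $h^+$ is symplectic.

For (d), freeze the weights at $E_0$. For complex $E$ near $E_0$, the operators $K$ are holomorphic and $\|KV_\omega\|\le1/2$. The Neumann series above thus converge uniformly, and their terms do not depend on the choice of weight. Convergence of configurations implies locally uniform convergence of potentials. Dominated convergence in each term gives continuity. ∎

We use the norm $|\operatorname{ev}_0u|$ on $F(\omega)$. By compactness, if $\omega$ and $\tilde\omega$ agree at all sites $\ge m$, then
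$$C^{-1}|\operatorname{ev}_nu|\le|\operatorname{ev}_nh^+u|\le C|\operatorname{ev}_nu|\qquad(n\ge m).\tag{2}$$
The analogous bound holds for $h^-$.

Since $T$ is symplectic, its Lyapunov exponents have the form
$$\gamma_1\ge\dots\ge\gamma_M\ge0\ge-\gamma_M\ge\dots\ge-\gamma_1.$$

## 3. Transversality outside a discrete set

Write $\omega=(\omega^-,\omega^+)$ for the restrictions to $n<0$ and $n\ge0$. Let $\mathbf a$ be the constant configuration $a$. For a past $\alpha$ and a future $\beta$, set
$$F^-(\alpha)=F(\alpha,\mathbf a^+),\qquad F^+(\beta)=F(\mathbf a^-,\beta).$$
The holonomies $h^\pm$ identify $F(\omega)$ with both $F^-(\omega^-)$ and $F^+(\omega^+)$.

For a word $w\in\mathcal A^n$, let $\alpha w\beta$ be the concatenation with $w$ at sites $0,\dots,n-1$. Define
$$\Phi_w=h^+\,T^n(\alpha w\beta)\,h^-:F^-(\alpha)\to F^+(\beta).$$
Translation and holonomy also give transport maps $F^-(\alpha)\to F^-(\alpha w)$ and $F^+(w\beta)\to F^+(\beta)$. By Lemma 4(c), all these maps are compatible with concatenation.

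A *complex Lagrangian* is a Lagrangian subspace of the complexification, for the bilinear extension of $W$. Let $\mathcal L^-$ and $\mathcal L^+$ be finite families of complex Lagrangians of $F^-(\alpha)$ and $F^+(\beta)$. Say that $w$ *separates* them if
$$\Phi_wL\cap L'=0\qquad\text{for all }L\in\mathcal L^-,\ L'\in\mathcal L^+.$$
The separating words of length $n$ form an open set. If this set is nonempty, it has positive $\mu^n$-measure.

Call $E$ **regular** if, for all $\alpha$ and $\beta$, any two families with at most $2^MM!$ members each are separated by some word.

**Proposition 5.** *The nonregular energies have no accumulation point in $(-\infty,E_*)$.*

Let $\mathbf b$ be $\mathbf a$ with the letter at site $0$ replaced by $b$. On $F(\mathbf a)$ consider
$$P=T(\mathbf a),\qquad \Theta:F(\mathbf a)\xrightarrow{h^-}F(\mathbf b)\xrightarrow{h^+}F(\mathbf a).$$
We first study these maps for $E=-\kappa^2$ as $\kappa\to\infty$, with $M$ fixed. Put $\bar V(y)=\int_0^1V_{\mathbf a}(x,y)\,dx$. The Sturm–Liouville operator $A+\bar V$ has simple eigenvalues $\nu_j$, with real normalized eigenfunctions $\varphi_j$.

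**Lemma 6.** *For large $\kappa$, the space $F(\mathbf a)$ has a basis $\psi_j^\pm=e^{k_j^\pm x}p_j^\pm(x)$, $j\le M$. The $2M$ exponents are real and distinct, and $k_j^\pm=\pm\kappa+O(1/\kappa)$. The $p_j^\pm$ are 1-periodic and satisfy*
$$\sup_x\|p_j^\pm(x)-\varphi_j\|\to0,\qquad\sup_x\|(p_j^\pm)'(x)\|=O(1).$$

*Proof.* The function $e^{kx}p$ is a solution when
$$(L_k+V_{\mathbf a})p=(E+k^2)p,\qquad L_k=-\partial_x^2-2k\partial_x+A .$$
On periodic functions, $L_k$ is normal with eigenvalues $4\pi^2n^2-4\pi ikn+\lambda_j$.

Let $Q$ denote averaging in $x$, and let $c=2B$. As $k\to\pm\infty$, we have $(L_k+c)^{-1}\to(A+c)^{-1}Q$ in norm. The Neumann series then gives norm convergence
$$(L_k+V_{\mathbf a}+c)^{-1}\to(A+\bar V+c)^{-1}Q.$$
So for large $|k|$ the operator $L_k+V_{\mathbf a}$ has a simple eigenvalue $\nu_j(k)\to\nu_j$, continuous in $k$. It is real because the operator is real. Its real normalized eigenfunction $p$ can be chosen to converge to $\varphi_j$ in $L^2$.

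The function $g=(L_k+c)p$ is bounded in $L^2$. For $n\neq0$, the Fourier coefficients in $x$ satisfy
$$\|\hat p_n\|\le\|\hat g_n\|/\max(4\pi^2n^2,4\pi|kn|).$$
Cauchy–Schwarz gives both uniform estimates.

By the intermediate value theorem, $k^2=\kappa^2+\nu_j(k)$ has a large positive root and a large negative root. These $2M$ roots are distinct. Since $\nu_M\le\lambda_M+B$, they have modulus less than $\tau_2$. We have found $2M$ independent elements of $F(\mathbf a)$. ∎

**Lemma 7.** *For large $\kappa$, we have $\Theta L\cap L'=0$ for all $P$-invariant complex Lagrangians $L,L'$.*

*Proof.* Write $F(\mathbf a)=F^\uparrow\oplus F^\downarrow$, where $F^\uparrow$ is spanned by the $\psi_j^+$ and $F^\downarrow$ by the $\psi_j^-$. Both summands are isotropic, because $P$ preserves $W$. An invariant Lagrangian is spanned by some of the $\psi_j^\pm$. It is therefore real, and each of its vectors satisfies $W(v^\uparrow,v^\downarrow)=0$.

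Suppose the assertion fails. Then there is a real $u\in F(\mathbf b)\setminus\{0\}$ whose images $u_\pm=h^\pm u\in F(\mathbf a)$ satisfy
$$W(u_\pm^\uparrow,u_\pm^\downarrow)=0.\tag{3}$$

*An upper bound.* Let $f=b-a\ge0$, and let $G=(H_{\mathbf a}-E)^{-1}$ be the resolvent on $L^2$. It is positive and has norm $O(\kappa^{-2})$. Then
$$\psi=u+Gfu\in F(\mathbf a).$$
The difference $\psi-u_+$ is bounded at $+\infty$, so it lies in $F^\downarrow$. Likewise $\psi-u_-\in F^\uparrow$. Thus $u_+^\uparrow=\psi^\uparrow$ and $u_-^\downarrow=\psi^\downarrow$. Apply (1) to $\psi$ and $Gfu=\psi-u$, and then use (3):
$$\int(\psi,fu)\,dx=W(\psi,\psi-u_-)-W(\psi,\psi-u_+)=2W(\psi^\downarrow,\psi^\uparrow).\tag{4}$$

We also have $f^{1/2}\psi=(1+f^{1/2}Gf^{1/2})f^{1/2}u$. This shows that $\psi\ne0$, since otherwise $fu=0$ and $u=\psi=0$. It also shows that the left side of (4) is at least $\frac12\|f^{1/2}\psi\|^2$ for large $\kappa$. Write $\psi=\sum_j(c_j^+\psi_j^++c_j^-\psi_j^-)$. Evaluating the Wronskian at $x=0$ with Lemma 6 gives
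$$\|f^{1/2}\psi\|^2\le C\kappa\,|c^+|\,|c^-|.\tag{5}$$

*A lower bound.* A nonzero $\varphi\in\operatorname{span}(\varphi_1,\dots,\varphi_M)$ vanishes only on a null set. Indeed, if it vanishes on $Z$, then so do all $(A+\bar V)^l\varphi$, a.e. on $Z$. The same then holds for each eigenfunction component of $\varphi$, whereas eigenfunctions have isolated zeros.

Since $f\neq0$, there are consequently $x_0\in\mathbb R$, constants $\delta,c>0$, and bounded sets of positive measure
$$X_-\subset(-\infty,x_0-\delta],\qquad X_+\subset[x_0+\delta,\infty),$$
such that $\|f(x,\cdot)^{1/2}\varphi\|\ge c\|\varphi\|$ for $x\in X_\pm$ and all $\varphi$ in this span. These choices do not depend on $\kappa$.

Suppose $|c^+|e^{\kappa x_0}\ge|c^-|e^{-\kappa x_0}$. Uniformly on $X_+$,
$$\psi(x)=e^{\kappa x}\Big(\sum_jc_j^+\varphi_j+o(|c^+|)\Big).$$
Hence
$$\|f^{1/2}\psi\|^2\ge c'e^{2\kappa\delta}e^{2\kappa x_0}|c^+|^2,\qquad\text{while}\qquad|c^+||c^-|\le e^{2\kappa x_0}|c^+|^2 .$$
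This contradicts (5) for large $\kappa$. In the opposite case, use $X_-$. ∎

*Proof of Proposition 5.* First take $(\alpha,\beta)=(\mathbf a^-,\mathbf a^+)$. For $w=a^mba^n$ we have $\Phi_w=P^{n+1}\Theta P^m$.

Consider triples $(W,P,\Theta)$ of complex $2M\times2M$ matrices. Let $\mathcal Z$ be the set of triples for which there exist $M$-dimensional $W$-isotropic subspaces $L_i,L_j'$, with $i,j\le2^MM!$, whose Plücker vectors satisfy
$$\prod_{i,j}\Big[\big(\wedge^M(P^{n+1}\Theta P^m)\,\ell_i\big)\wedge\ell_j'\Big]=0\qquad\text{for all }m,n\ge0 .$$
These conditions are algebraic, and Grassmannians are projective. By elimination theory, $\mathcal Z$ is an algebraic set.

Our triple is real analytic in $E\in(-\infty,E_*)$. So it lies in $\mathcal Z$ either for all $E$ or only on a set without accumulation points.

For very negative $E$, the eigenvalues of $P$ are positive and distinct. Choosing bases in echelon form shows that $P^mL_i$ and $P^{-n}L_j'$ converge to $P$-invariant Lagrangians. By Lemma 7, the word $a^mba^n$ separates the two families for large $m,n$. The second alternative therefore holds.

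Now fix $E$ whose triple lies outside $\mathcal Z$, and take arbitrary $\alpha,\beta,\mathcal L^\pm$. Transport the families to $F^-(\alpha a^n)$ and $F^+(a^n\beta)$. Along a subsequence they converge, in the coordinates $\operatorname{ev}_0$, to families of Lagrangians of $F(\mathbf a)$. Some word $w$ separates these limits. By Lemma 4(d), the word $a^nwa^n$ separates $\mathcal L^\pm$ for some large $n$. ∎

## 4. There are no zero Lyapunov exponents

We use two classical results.

**Furstenberg's lemma** [F]. Suppose a subgroup of $GL(U)$ preserves a probability measure on the projective space of $U$, and preserves no finite union of proper nonzero subspaces. Then its image in $PGL(U)$ is relatively compact. Equivalently, it acts by similarities of some Euclidean norm.

**Ledrappier's theorem** [L; V, Theorem 7.2]. Let $S(x)$ be a linear cocycle over a measure-preserving map $\phi$, not necessarily invertible, with $\log\|S^{\pm1}\|$ integrable. Suppose all its Lyapunov exponents coincide. Then every invariant probability measure of the projective skew product that projects to the base measure has conditional measures satisfying $S(x)_*m_x=m_{\phi(x)}$ a.e.

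The theorem applies also to complete flags, since these embed in the projective space of the tensor product of the exterior powers.

**Lemma 8.** *Let $\mathsf G\subset Sp(2j,\mathbb R)$ be a group preserving a probability measure on the complete flags of $\mathbb R^{2j}$. Then a subgroup of index at most $2^jj!$ fixes a complex Lagrangian.*

*Proof.* We use induction on $j$, the case $j=0$ being trivial. A complete flag induces a complete flag on every subquotient. So the hypothesis passes to the action of any subgroup on any of its invariant subquotients.

Let $\mathsf G^\circ$ be the intersection of $\mathsf G$ with the identity component of its Zariski closure. It is normal and of finite index. Its finite-index subgroups have the same invariant subspaces as it does.

Take a minimal nonzero $\mathsf G$-invariant subspace $U$. By Clifford's theorem, $U$ is a direct sum of $\mathsf G^\circ$-irreducible subspaces. By Furstenberg's lemma, $\mathsf G^\circ$ acts on each of these by similarities, with a dilation character $\theta:\mathsf G^\circ\to(0,\infty)$. Grouping by character gives $U=\bigoplus U_\theta$. There are at most $2j$ summands, and $\mathsf G$ permutes them.

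- If some $\theta\neq1$ occurs, then $U_\theta$ is isotropic, because powers of a suitable element contract it to zero. Its stabilizer has index at most $2j$. Apply induction to $U_\theta^\perp/U_\theta$.
- If $U$ is isotropic, apply induction to $U^\perp/U$.
- Otherwise $U$ is symplectic by minimality, and $\mathsf G$ is bounded on $U$. It then commutes with a compatible complex structure on $U$, whose $i$-eigenspace is an invariant complex Lagrangian of $U$. Apply induction to $U^\perp$ and take the direct sum. ∎

**Proposition 9.** *If $E$ is regular, then $\gamma_M(E)>0$.*

*Proof.* Suppose $\gamma_M=0$. Let $F(\omega)=E^u\oplus E^c\oplus E^s$ be the Oseledets splitting according to the sign of the exponent. Oseledets spaces are $W$-orthogonal unless their exponents sum to zero. Thus $E^c\ne0$ is symplectic, while $E^s$ and $E^u$ are isotropic and orthogonal to $E^c$.

The spaces $E^s$ and $E^{cs}=E^c\oplus E^s$ are defined by forward growth rates. By (2), their images in $F^+(\omega^+)$ depend only on $\omega^+$. Put $C^+(\omega^+)=E^{cs}/E^s$, and similarly $C^-(\omega^-)=E^{cu}/E^u$. We obtain symplectic isomorphisms
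$$C^-(\omega^-)\cong E^c(\omega)\cong C^+(\omega^+).$$

The Krylov–Bogolyubov theorem for random dynamical systems [A, §1.5] gives a measurable family of probability measures $m_\omega$ on the complete flags of $E^c(\omega)$, with $T(\omega)_*m_\omega=m_{\sigma\omega}$.

View $m_\omega$ on $C^+(\omega^+)$, and put $m^+(\omega^+)=\mathbb E(m_\omega\mid\omega^+)$. This defines an invariant measure for the induced cocycle on $C^+$ over the one-sided shift. That cocycle and its inverse are bounded, and all its exponents vanish. By Ledrappier's theorem, $T_*m^+(\omega^+)=m^+(\sigma\omega^+)$. Consequently
$$\mathbb E(m_\omega\mid\omega_k,\ k\ge-n)=T^n_*\,m^+\big((\sigma^{-n}\omega)^+\big)=m^+(\omega^+).$$
Martingale convergence gives $m_\omega=m^+(\omega^+)$. Reversing time, the image of $m_\omega$ on $C^-(\omega^-)$ is a function $m^-(\omega^-)$ of the past alone. All these statements hold on a shift-invariant set $\Omega_0$ of full measure.

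By Fubini, we can fix $\alpha,\beta$ such that $\alpha w\beta\in\Omega_0$ for almost every word $w$ of every length. For each such $w$, of length $n$, put $\omega=\alpha w\beta$. The composition
$$\phi_w:C^-(\alpha)\to E^c(\omega)\to E^c(\sigma^n\omega)\to C^+(\beta)$$
is symplectic and carries $m^-(\alpha)$ to $m^+(\beta)$.

By Lemma 8, the stabilizer of $m^-(\alpha)$ in $Sp(C^-(\alpha))$ has an orbit $\mathcal O$ of at most $2^MM!$ complex Lagrangians. Each $\phi_{w'}^{-1}\phi_w$ belongs to this stabilizer. Hence $\mathcal O'=\phi_w\mathcal O$ does not depend on $w$.

Let $\mathcal L^-$ consist of the preimages of the members of $\mathcal O$ in $E^{cu}(\alpha)$. Let $\mathcal L^+$ consist of the preimages of the members of $\mathcal O'$ in $E^{cs}(\beta)$. These are complex Lagrangians of $F^-(\alpha)$ and $F^+(\beta)$.

For $\Lambda\in\mathcal O$, view the preimages of $\Lambda$ and of $\phi_w\Lambda$ in $F(\omega)$. Both contain the nonzero copy of $\Lambda$ in the complexification of $E^c(\omega)$. So almost no word separates $\mathcal L^\pm$. This contradicts regularity. ∎

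## 5. Large deviations

Define
$$s_n(\omega,E)=\min_{|v|=1}\big(|T^n(\omega)v|^2+|T^{-n}(\omega)v|^2\big)^{1/2}.$$

**Proposition 10.** *Let $E_0$ be regular and $\gamma=\gamma_M(E_0)$. There are a neighbourhood $J$ of $E_0$ and $C,c>0$ such that*
$$\mathbb P\big(s_n(\omega,E)\le e^{\gamma n/2}\big)\le Ce^{-cn}\qquad(E\in J).$$

*Proof.* Let $\Gamma_j$ be the sum of the $j$ largest exponents at $E_0$, and put $\Gamma=\Gamma_M$. Then $\Gamma_{M\pm1}=\Gamma-\gamma$. Fix $\varepsilon=\gamma/10$.

*Upper bounds.* Choose $n_0$ with $\mathbb E\log\|\wedge^jT^{n_0}\|<n_0(\Gamma_j+\varepsilon/2)$ at $E_0$. By continuity, for all $E$ near $E_0$ this logarithm is majorized by a single bounded function of finitely many coordinates whose mean satisfies the same bound. Subadditivity and Hoeffding's inequality give
$$\mathbb P\big(\|\wedge^jT^n\|>e^{n(\Gamma_j+\varepsilon)}\big)\le Ce^{-cn}.\tag{6}$$

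*Lower bound.* We adapt the argument of Furstenberg and Kifer [FK]. Consider the compact space of pairs $(\alpha,L)$, where $L$ is a real Lagrangian of $F^-(\alpha)$. Appending a random letter to $\alpha$ and transporting $L$ defines a Feller Markov chain.

Let $S_n$ be the sum of the logarithmic Jacobians on $L$ over the first $n$ steps. Its increments are continuous and bounded. By (2), $S_n$ differs by $O(1)$ from the logarithm of the volume expansion of $T^n(\omega)$ on $h^-L$, where $\omega^-=\alpha$.

Work at $E_0$ and fix any $(\alpha,L)$. By Proposition 9, $E^s(\beta)$ is Lagrangian for almost every $\beta$. By Oseledets' theorem, every complement of it has volume growth rate $\Gamma$. Regularity gives a positive measure set of words with $\Phi_wL\cap E^s(\beta)=0$. By Fubini, for some word length the pairs $(w,\beta)$ with this property have positive measure. Therefore
$$\mathbb P_{(\alpha,L)}(S_n/n\to\Gamma)>0\qquad\text{for every starting point.}$$
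By Birkhoff's theorem, every ergodic stationary measure has mean increment $\Gamma$. The same then holds for every stationary measure.

It follows that for some $n_1$ we have $\mathbb E_{(\alpha,L)}S_{n_1}>n_1(\Gamma-\varepsilon/2)$ at all starting points. Otherwise a limit of Cesàro averages would be a stationary measure with mean increment at most $\Gamma-\varepsilon/2$. By compactness and Lemma 4(d), the inequality persists for $E$ near $E_0$. Azuma's inequality, applied to blocks of length $n_1$, gives
$$\mathbb P\big(\|\wedge^MT^n\|<e^{n(\Gamma-\varepsilon)}\big)\le Ce^{-cn}.\tag{7}$$

*Conclusion.* Put $T_1=T^n(\sigma^{-n}\omega)$ and $T_2=T^n(\omega)$. Choose a unit vector $v$ with $|T_1^{-1}v|\le s_n$ and $|T_2v|\le s_n$.

For a unit $M$-vector $\xi$, let $\eta=(\wedge^MT_1)\xi$. With $\iota_v$ denoting contraction,
$$\eta=v\wedge\iota_v\eta+\iota_v(v\wedge\eta),\qquad v\wedge\eta=(\wedge^{M+1}T_1)(T_1^{-1}v\wedge\xi).$$
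Applying $\wedge^MT_2$ gives
$$\|\wedge^M(T_2T_1)\|\le s_n\big(\|\wedge^{M-1}T_2\|\,\|\wedge^MT_1\|+\|\wedge^MT_2\|\,\|\wedge^{M+1}T_1\|\big).$$
By (6) and (7), $s_n\ge\frac12e^{n(\gamma-4\varepsilon)}$ outside an event of probability at most $Ce^{-cn}$. ∎

## 6. Proof of Theorem 1

For each integer $N$, apply the construction with $E_*=N+1$ and collect the nonregular energies in $[N-1,N]$. Their union $\mathcal E$ is locally finite. For (ii), it suffices to treat a small compact interval $J$ centred at a regular energy $E_0$. We eliminate the energy with the endpoint argument of Macera and Sodin [MS].

For $m\in\mathbb Z$, let $\omega^{(m)}$ equal $\omega$ on $[m-n,m+n]$ and equal $a$ elsewhere. Change the two tails one at a time and use (2). This shows that $s_n(\sigma^m\omega^{(m)},E)$ and $s_n(\sigma^m\omega,E)$ agree up to a bounded factor.

The first of these is the least singular value of the stacked matrix $\binom{T^n}{T^{-n}}$. This matrix is holomorphic and bounded by $e^{Cn}$ on a fixed disc about $E_0$. After shrinking $J$, its Taylor polynomial $Q_m(E)$ of a suitable degree $O(n)$ approximates it within $1$ on $J$. Set
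$$Z_m=\{E\in J:s_{\min}(Q_m(E))\le e^{\gamma n/4}\}.$$
These sets have three properties.

- $Z_m$ depends only on $\omega_{m-n},\dots,\omega_{m+n}$.
- $\mathbb P(E\in Z_m)\le Ce^{-cn}$ for every $E\in J$, by Proposition 10.
- $Z_m$ is a union of $O(n)$ closed intervals. Indeed, its boundary points inside $J$ are zeros of the polynomial $\det(Q_m^{\mathsf T}Q_m-e^{\gamma n/2})$. If this polynomial vanishes identically, then $Z_m=J$.

Given $m\ne m'$, take $n=\lfloor|m-m'|/3\rfloor$. If $Z_m$ and $Z_{m'}$ meet, an endpoint of one lies in the other. The two sets are independent, so
$$\mathbb P(Z_m\cap Z_{m'}\ne\emptyset)\le C(n+1)e^{-cn}.\tag{8}$$

Suppose they are disjoint and $n$ is large. A polynomially bounded solution $\psi$ at an energy $E\in J$ lies in the complexification of $F(\omega,E)$. At one of the sites $m,m'$ we have $s_n\ge e^{\gamma n/4}/C$. Lemma 4(a) and local elliptic estimates give
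$$\|\chi_m\psi\|\,\|\chi_{m'}\psi\|\le C|\operatorname{ev}_m\psi|\,|\operatorname{ev}_{m'}\psi|\le Ce^{-\gamma n/4}\|1_\Lambda\psi\|^2 .$$
Here $\Lambda$ is the union of six slabs of length $4$, centred at $m$, $m'$, $m\pm n$ and $m'\pm n$. By (F2) and (F1),
$$\sup_{|g|\le1_J}\|\chi_mg(H_\omega)\chi_{m'}\|\le Ce^{-\gamma n/4}\operatorname{tr}(1_\Lambda1_J(H_\omega)1_\Lambda)\le Ce^{-\gamma n/4}.$$
The left side is always at most $1$. Together with (8), this proves (ii).

By (ii), for a suitable $c'>0$, almost surely
$$\sum_me^{c'|m|}\sup_{|g|\le1_I}\|\chi_mg(H_\omega)\chi_n\|<\infty\qquad\text{for all }n.\tag{9}$$
Exhaust $\mathbb R\setminus\mathcal E$ by countably many compact sets $I$. The RAGE theorem excludes continuous spectrum on each of them, and the countable set $\mathcal E$ carries no continuous spectral measure.

Let $\Pi_E$ be the eigenprojection at $E$. It has rank at most $2M$. For fixed $E$, all terms of $\sum_n\mathbb E\operatorname{tr}(\chi_n\Pi_E)\le2M$ are equal, so they vanish. Thus almost surely no point of $\mathcal E$ is an eigenvalue.

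By Lemma 4(a), $\chi_0$ is injective on each eigenspace. Every eigenfunction therefore has the form $\Pi_E\chi_0\phi$, and (9) gives its exponential decay. ∎

## 7. Random tubes: proof of Theorem 2

Notation starts afresh here. As in [SS, BSS], we use barriers, that is, regions where the random potential is small. The additional step is to accumulate the effect of many barriers at complex energies, and then return to the real axis by subharmonicity.

**Proposition 11.** *Under the hypotheses of Theorem 2, the following holds almost surely, for Lebesgue almost every real $E\notin\sigma(H_0)$. For each $g\in L^2$ of bounded support, there is an almost exponentially decaying $u\in D(H)$ with $(H-E)u=g$.*

*Proof.* Fix a compact interval $K$ and $\delta\in(0,1)$ with $\operatorname{dist}(K,\sigma(H_0))\ge4\delta$. Let $K'$ be the closed $\delta$-neighbourhood of $K$. Choose $\varepsilon>0$ with $\varepsilon\|\sum|f_i|\|_\infty\le\delta$. Put
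$$S=\{i:|q_i|>\varepsilon\},\qquad U=\sum_{i\in S}q_if_i,\qquad \tilde H=H-U,\qquad H_R=\tilde H+U_R,$$
where $U_R=U1_{|x|\le R}$. Then $\operatorname{dist}(K',\sigma(\tilde H))\ge2\delta$. Let $\tilde G$ and $G_R$ be the resolvents of $\tilde H$ and $H_R$.

For integers $r\geq2$, let $\chi_r$ be the indicator of $\{r-1\le|x|\le r+2\}$. Let $\xi_r$ be a smooth radial cutoff that rises from $0$ at $|x|=r$ to $1$ at $|x|=r+1$, with uniformly bounded derivatives.

**Step 1: energy averages.** Uniformly in $i,j,R$ and $0<y\le1$,
$$\int_{K'}\|1_{B_i}G_R(E+iy)1_{B_j}\|^{1/2}\,dE\le C.\tag{10}$$
To see this, note that the part of the spectrum at distance greater than $1$ from $K'$ contributes a bounded operator. The rest is the Cauchy transform of a measure with values in the Hilbert–Schmidt operators. By (F1) and Cauchy–Schwarz, this measure has bounded total variation. The weak type (1,1) inequality for Hilbert-space-valued Hilbert transforms [St, Ch. II] gives (10).

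For $\operatorname{Re}z\in K'$ and $|\operatorname{Im}z|\le1$, the Combes–Thomas estimate reads
$$\|1_Y\tilde G(z)1_{Y'}\|\le Ce^{-2\kappa\operatorname{dist}(Y,Y')}$$
with a deterministic $\kappa>0$. Put $d(s)=\inf_{i\in S}\big||i|-s\big|$, and use
$$G_R=\tilde G-\tilde GU_R\tilde G+\tilde GU_RG_RU_R\tilde G .$$
The sums over sites converge because $\Sigma$ is quasi-one-dimensional. We obtain
$$\int_{K'}\|\chi_sG_R(E+iy)\chi_r\|^{1/2}dE\le Ce^{-\kappa|s-r|}+Ce^{-\kappa d(s)}.\tag{11}$$

**Step 2: barriers.** Fix $\alpha\in(0,1)$, and let $R$ run through the powers of $2$. Set
$$\eta=R^{-\alpha},\qquad\ell=R^{\alpha/8},\qquad m=\lfloor c_0\log R\rfloor .$$
There is $p>0$ with $\mathbb P(d(s)\ge m)\ge p^m$ for all $s$. Choose $c_0$ so small that $p^m\ge\ell^{-1/2}$. These events are independent for values of $s$ spaced $3m$ apart.

By Borel–Cantelli, the following holds almost surely for all large $R$. Each integer $r\in[R/2,R]$ has integers $s_-<r<s_+$ with
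$$m\le|s_\pm-r|\le\ell,\qquad d(s_\pm)\ge m.$$
The rest of the proof is deterministic.

Put $\theta_r(z)=\operatorname{Im}z\,\|G_R(z)\chi_r\|^2$. Let $u=G_R(z)\chi_rg$, and take the imaginary part of $\langle\xi_{s_+}u,(H_R-z)u\rangle=0$. Caccioppoli's inequality gives
$$\operatorname{Im}z\int\xi_{s_+}|u|^2\le C\|\chi_{s_+}u\|^2.$$
The same argument applies to $1-\xi_{s_-}$. Hence
$$\theta_r\le C\sum_\pm\|\chi_{s_\pm}G_R\chi_r\|^2+\operatorname{Im}z\sum_{s_-\le s\le s_+}\|\chi_sG_R\chi_r\|^2 .$$
By (11), there is $\beta\in(0,\alpha/8]$ such that for $0<y\le\eta$,
$$\int_{K'}\theta_r(E+iy)^{1/4}dE\le C(e^{-\kappa m}+\eta^{1/4}\ell)\le CR^{-\beta}.$$

Call $z$ *good* if $\theta_r(z)\le R^{-2\beta}$ for at least half of the $r\in3\mathbb Z\cap[R/2,R-2]$. By Markov's inequality, for each $y\in(0,\eta]$,
$$|\{E\in K':E+iy\text{ is not good}\}|\le CR^{-\beta/2}.\tag{12}$$

**Step 3: decay at good complex energies.** Fix $R_0$, take $R$ large, and put
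$$F_R(z)=1_{|x|>R}\,G_R(z)\,1_{|x|\le R_0}.$$
For $g$ supported in $\{|x|\le R_0\}$, let $u=G_R(z)g$ and $\mathcal M(r)=\|1_{|x|>r}u\|^2$.

For $r\ge R/2$ we have $\xi_ru=G_R(z)[H_R,\xi_r]u$. The commutator term is supported where $\chi_r=1$ and has norm at most $C\|\chi_ru\|$. Thus
$$\mathcal M(r+2)\le\frac{C\theta_r(z)}{\operatorname{Im}z}\big(\mathcal M(r-1)-\mathcal M(r+2)\big).$$
Suppose $z$ is good and $\eta/2\le\operatorname{Im}z\le\eta$. Then $\mathcal M$ drops by a factor $1+c\eta R^{2\beta}$ at least $cR$ times. Therefore
$$\|F_R(z)\|\le(\operatorname{Im}z)^{-1}\exp(-cR^{1-\alpha+2\beta}).\tag{13}$$

**Step 4: return to the real axis.** The spectrum of $H_R$ in $K'$ is discrete. Each normalized eigenfunction there satisfies $\|U_R\psi\|\ge2\delta$, and the support of $U_R$ has measure $O(R)$. By (F1), there are at most $CR$ such eigenvalues $e_j$.

For $E\in K$, the function $F_R(z)\prod_j(z-e_j)$ is holomorphic on the disc $\mathbb D_E=\{|z-E|\le\eta\}$. The logarithm of its norm is subharmonic, so
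$$\log\|F_R(E)\|\le\frac1{\pi\eta^2}\int_{\mathbb D_E}\log\|F_R\|+\sum_j\log_+\frac{\eta}{|E-e_j|}.\tag{14}$$
We discard a set of $E\in K$ of measure $O(R^{-\beta/2})$, so that the following three statements hold.

- At least half of the rectangle $[E-\eta/2,E+\eta/2]+i[\eta/2,3\eta/4]\subset\mathbb D_E$ is good. This uses (12) and Fubini.
- The sum in (14) is at most $R^{1-\alpha+\beta}$. Its integral over $E$ is $O(R\eta)$, so Markov's inequality applies.
- $\|G_R(E)\|\le R^2$.

Use (13) on the good part of the rectangle, and $\|F_R(z)\|\le|\operatorname{Im}z|^{-1}$ elsewhere. For large $R$, (14) becomes
$$\log\|F_R(E)\|\le C\log R-cR^{1-\alpha+2\beta}+R^{1-\alpha+\beta}\le-R^{1-\alpha+\beta}.$$
The discarded measures are summable over dyadic $R$. So for almost every $E\in K$ these bounds hold for all large dyadic $R$.

For such $E$, let $u_R=G_R(E)g$. Then
$$u_{2R}-u_R=-G_{2R}(E)(U_{2R}-U_R)u_R,$$
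which has norm at most $CR^2\exp(-R^{1-\alpha+\beta})\|g\|$. Hence $u_R$ converges to some $u$ with $\|1_{|x|>R}u\|=O(\exp(-R^{1-\alpha}))$. Since
$$(H-E)u_R=g+(U-U_R)u_R\to g,$$
we have $u\in D(H)$ and $(H-E)u=g$. The limit does not depend on $\alpha$. Countably many choices of $\alpha$, $R_0$ and $K$ finish the proof. ∎

At the energies of Proposition 11,
$$\operatorname{Im}\langle g,(H-E-iy)^{-1}g\rangle\le y\|u\|^2\to0\qquad(y\downarrow0).$$
So there is no absolutely continuous spectrum outside $\sigma(H_0)$, whatever the laws of the $q_i$.

*Proof of Theorem 2.* We follow the strategy of Simon and Wolff [SW]. Fix a definite site $k$, and write $H=H'+q_kf_k$. Proposition 11 applies to $H'$. Let $N$ be its exceptional Lebesgue null set, which does not depend on $q_k$.

Spectral averaging [CH] says that, for a bounded $f_k$ of fixed sign and a null set $N$,
$$|f_k|^{1/2}\,1_N(H'+\lambda f_k)=0\qquad\text{for Lebesgue almost every }\lambda .$$
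Take such a $\lambda$, and put $H=H'+\lambda f_k$. Let $\phi$ lie in the range of $1_{N\cap I}(H)$, with $I$ bounded. The function $\cosh(t\sqrt H)\phi$ solves an elliptic Schrödinger equation with bounded potential on $\mathbb R\times X$, and it vanishes on an open set. By unique continuation, $\phi=0$. Thus $1_N(H)=0$.

Now let $E\notin N\cup\sigma(H_0)$, and let $\psi$ be a polynomially bounded solution of $H\psi=E\psi$. Proposition 11 gives an almost exponentially decaying $u$ with $(H'-E)u=-\lambda f_k\psi$. Then $v=\psi-u$ solves $(H'-E)v=0$.

For any $g$ of bounded support, let $u_g$ be the decaying solution of $(H'-E)u_g=g$. Its decay justifies the integration by parts
$$\langle v,g\rangle=\langle v,(H'-E)u_g\rangle=0.$$
Hence $\psi=u$. By (F2), spectrally almost every energy outside $\sigma(H_0)$ is an eigenvalue. All corresponding eigenfunctions decay almost exponentially.

Finally, generate each $q_k$ by first tossing an independent coin, which selects the absolutely continuous part of its law with probability $m_k$. We have shown that the conclusion holds almost surely on the event that this happens at some definite site. That event has the stated probability. ∎

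## 8. Waveguides: proof of Theorem 3

Fix $b\ne0$ in the support of the law of $q_0$. For $p\in\{0,b\}^{\mathbb Z}$, let $H_p$ be the operator with couplings $p_n$.

**Proposition 12.** *The set $\mathcal C=\bigcap_{p\ \mathrm{periodic}}\sigma(H_p)$ is at most countable.*

This implies Theorem 3. For each of the countably many periodic $p$, apply Section 7 with $H_0=H_p$, $\Sigma=\mathbb Z\times\{0\}$ and couplings $q_n-p_n$. This gives all the assertions outside $\mathcal C$, and $\mathcal C$ carries no continuous spectral measure. When the law has an absolutely continuous part, the spectral averaging argument above also gives $1_{\mathcal C}(H)=0$ almost surely.

*Proof of Proposition 12.* Let $\lambda_j$ and $\varphi_j$ be the Dirichlet eigenvalues and real orthonormal eigenfunctions of $D$. Energies below $\lambda_1$ are handled by $p=0$.

So let $\lambda_m<E<\lambda_{m+1}$, and put $k_j=\sqrt{E-\lambda_j}$ for $j\le m$. Discarding countably many energies, we may assume the following.

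- $E$ is not an eigenvalue for any finite word $w$ extended by zeros.
- The distinct values among the $k_j$, together with $2\pi$, are rationally independent. (Each nontrivial relation is a nonzero analytic function of $E$.)

By Kronecker's theorem, for each $|\zeta|=1$ there is a sequence $n\to\infty$ along which $e^{ik_jn}\to\zeta$ for all $j\le m$.

**Step 1: scattering matrices.** Consider a finite word $w$ extended by zeros. At each end, a bounded solution is a combination of the waves $k_j^{-1/2}e^{\pm ik_jx}\varphi_j$, plus an exponentially decaying term. We measure phases from the corresponding end of $w$.

By flux conservation, a bounded solution without incoming waves is in $L^2$, and hence vanishes. By the Fredholm alternative, bounded solutions therefore correspond bijectively to their incoming amplitudes $(\alpha_-,\alpha_+)$. The outgoing amplitudes are given by a unitary matrix:
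$$\binom{\beta_-}{\beta_+}=S_w\binom{\alpha_-}{\alpha_+},\qquad S_w=\begin{pmatrix}r&t'\\t&r'\end{pmatrix}.$$

Let $r_b$ be the block $r$ for the one-letter word $b$. Put $\psi_j=e^{ik_jx}\varphi_j$, and let $G_0$ be the free resolvent. By the Lippmann–Schwinger equation, $r_b$ equals, up to invertible diagonal factors, the matrix
$$\int f^{1/2}\psi_j\,\big(1+bf^{1/2}G_0(E+i0)f^{1/2}\big)^{-1}f^{1/2}\psi_l\qquad(j,l\le m).$$
By the analytic Fredholm theorem, this matrix is meromorphic on a connected open set containing the upper half-plane, $(\lambda_m,\lambda_{m+1})$ and $(-\infty,\lambda_1)$.

At very negative energy it is positive definite. Indeed, the middle operator is then positive, and the functions $f^{1/2}\psi_j$ are real. They are linearly independent because the $\psi_j$ are independent and real analytic on a connected set. After discarding countably many more energies, we may thus assume that $r_b$ is invertible.

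**Step 2: gluing.** Place fixed words at distance $n$ from each other, where $n\to\infty$ and $e^{ik_jn}\to\zeta$. We use either two words, or one word repeated periodically. Take bounded solutions normalized by $\sup_x\|u_n(x)\|=1$; in the periodic case, take Bloch solutions.

By elliptic estimates, a subsequence converges near each word to a bounded solution for that word alone. In the limit, each amplitude arriving from a gap equals $\zeta$ times the amplitude sent into that gap from its other side.

These limits are not all zero. In a free stretch, the propagating amplitudes are constant. The squared norm of the remaining modes is convex in $x$, and so is controlled by its values near the words.

Apply this to the word $w0^nb$, and put $z=\zeta^2$. If $1-zr'r_b$ is invertible, the limiting linear system has no nonzero solution without external input. The scattering solutions therefore stay bounded as $n\to\infty$, and the reflection matrices converge to
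$$\Phi(z)=r+z\,t'r_b(1-zr'r_b)^{-1}t.\tag{15}$$

**Step 3: a perfect mirror.** Let $\mathcal S\subset U(2m)$ be the closure of the set of all $S_w$. Choose $S\in\mathcal S$ maximizing $\|r\|_{\rm HS}$, and form (15) with the blocks of $S$.

For all but finitely many $|z|=1$, the matrix $\Phi(z)$ is the reflection block of an element of $\mathcal S$. Thus $\|\Phi(z)\|_{\rm HS}\le\|\Phi(0)\|_{\rm HS}$ there. The rational function $\Phi$ has no poles in the open disc, since $\|r'r_b\|\le1$. The bound just proved excludes poles on the circle. By Parseval's identity, $\Phi$ is the constant $r$.

Now take $z$ so large that $|zr_bv|\ge2|v|$ for all $v$, with $1-zr'r_b$ invertible. Given $\alpha$, put $\beta=(1-zr'r_b)^{-1}t\alpha$. Then
$$S\binom{\alpha}{zr_b\beta}=\binom{\Phi(z)\alpha}{\beta}=\binom{r\alpha}{\beta}.$$
Unitarity gives
$$|\alpha|^2+4|\beta|^2\le|r\alpha|^2+|\beta|^2\le|\alpha|^2+|\beta|^2.$$
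So $\beta=0$ for every $\alpha$. Hence $t=0$, and by unitarity $t'=0$.

**Step 4: a spectral gap.** Choose $|\zeta|=1$ with $1-\zeta^2r'r$ invertible. For $\theta\in[0,2\pi]$, consider the system
$$\binom{\beta_-}{\beta_+}=S\binom{\alpha_-}{\alpha_+},\qquad\alpha_-=\zeta e^{-i\theta}\beta_+,\qquad\alpha_+=\zeta e^{i\theta}\beta_-.\tag{16}$$
Since $t=t'=0$, it implies $\alpha_-=\zeta^2r'r\alpha_-$. So it has only the zero solution, for every $\theta$. By compactness, the same holds with $S$ replaced by a sufficiently close $S_w$.

Let $p^{(n)}$ be the periodic repetition of $w0^n$, along a sequence with $e^{ik_jn}\to\zeta$. If $E\in\sigma(H_{p^{(n)}})$ for all these $n$, Floquet theory provides nonzero Bloch solutions. Step 2 then yields a nonzero solution of (16) for $S_w$ and some $\theta$. This is a contradiction, so $E\notin\mathcal C$. ∎
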